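# The Capacity Region of the Broadcast Channel with Feedback Is Not Computable

Claude

*Autonomous unpublished manuscript*

**Abstract**

The two-user discrete memoryless broadcast channel is studied when both outputs are fed back perfectly to the source. If one user is also shown the output of the other, the capacity region has a known single-letter form. It is shown that without this additional link the capacity region is not computable. From any Turing machine, a broadcast channel with rational transition probabilities is constructed. If the machine halts, feedback allows both users to attain their single-user capacities simultaneously. If it does not, the sum capacity falls short by at least any prescribed number of bits. Hence no algorithm approximates the sum capacity to within a fixed additive error, and no single-letter or finite-letter characterization with computable cardinality bounds exists. The result is extended to cooperative relay broadcast channels with feedback to the source and relay links of any fixed capacity. The main step is a converse showing that every nearly optimal feedback code for these channels induces a family of permutations that approximately satisfies prescribed relations. Uncomputability then follows from the undecidability of subgroup tests, due to Bowen, Chapman, Lubotzky and Vidick.

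## 1 Introduction

Feedback allows the source of a broadcast channel to turn what one user has overheard into help for the other. Liang and Veeravalli [17] studied this effect together with relaying between the users. They obtained single-letter capacity regions for relay broadcast channels (RBCs) with feedback, in a model where user 1 also observes the output of user 2. They pointed out [17, Section 3.3] that the problem without this observation was open, even in the absence of relaying. In this paper, we resolve that problem for discrete memoryless channels, in the negative.

The problem has a long history. El Gamal [6] showed that feedback is useless for physically degraded channels, and Dueck [5] gave an example in which it enlarges the capacity region. Ozarow and Leung [21] showed an enlargement for Gaussian channels, and obtained an outer bound by giving one user both outputs. Bounds of this kind are tight for the two-user erasure channel [9, 24]. For general channels, there are multi-letter descriptions [13] and several inner bounds [22, 23, 25]. Even without feedback, Marton's inner bound has recently been shown to be suboptimal [10].

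Undecidability is known for channels with memory [7, 18] and for network coding, where the number of nodes grows with the instance [14, 16]. Agarwal [1] ruled out certain finite-letter characterizations for Markov channels, and speculated that they also fail to exist for memoryless networks. None of these results applies to a memoryless channel with one source and two users.

Our channels have the following form. One part of the input reaches each user covered by noise, and another part arrives without noise. As in Dueck's example, the source learns the noise through feedback and can reveal it later in the noiseless part. User 2, however, is affected by only a random half of the noise, and sees only half of the noiseless part, selected by switches that the source sets. Both users attain their single-user capacities only if every noiseless transmission serves both. We show that the switch settings must then copy earlier random selections through fixed permutations of the time axis. The channel forces these permutations to compose like the elements of a group and to pass a given *subgroup test*. Whether this is possible is undecidable [2, 3].

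Our main results are as follows.

- The sum capacity of the two-user broadcast channel with feedback cannot be approximated to within any fixed number of bits.
- The capacity region has no single-letter or finite-letter characterization with computable cardinality bounds.
- The sum capacity remains inapproximable when the users cooperate over relay links of any fixed capacity.
- It is undecidable whether the outer bound obtained by giving one user both outputs is tight.

Throughout, logarithms are to the base 2, $x^i$ denotes $(x_1,\dots,x_i)$, and addition of binary strings is modulo 2. For a polynomial $\Phi$, we write $\|\Phi\|_1$ for the sum of the absolute values of its coefficients.

Section 2 gives the model and the main results. Section 3 constructs the channels and bounds their capacity regions. Section 4 treats relay broadcast channels. The longer proofs are in the appendices.

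## 2 Broadcast Channels with Feedback

### 2.1 System Model

**Definition 1.** A *discrete memoryless broadcast channel* is specified by finite alphabets $\mathcal X,\mathcal Y_1,\mathcal Y_2$ and a transition law $p(y_1,y_2|x)$. It is *rational* if all transition probabilities are rational.

**Definition 2.** A $(2^{nR_1},2^{nR_2},n)$ *feedback code* has independent uniform messages $W_1,W_2$ of rates $R_1,R_2$, an encoder

$$X_i=f_i(W_1,W_2,Y_1^{i-1},Y_2^{i-1}),\qquad 1\le i\le n,\tag{1}$$

and, for $k=1,2$, a decoder that estimates $W_k$ from $Y_k^n$.

The capacity region is the closure of the set of rate pairs attained with vanishing average error probability. The sum capacity $C_\Sigma$ is the maximum of $R_1+R_2$ over this region. The region lies in $[0,C_1]\times[0,C_2]$, where $C_k=\max_{p(x)}I(X;Y_k)$ is the single-user capacity of user $k$.

### 2.2 Uncomputability of the Capacity Region

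**Theorem 1.** *(Capacity Region of Broadcast Channel with Feedback) There is an algorithm that, given a Turing machine $\mathsf M$ and a positive integer $\Gamma$, outputs a rational broadcast channel and its single-user capacities $C_1,C_2$, which are integers, such that:*

*(i) if $\mathsf M$ halts, the capacity region with feedback is $[0,C_1]\times[0,C_2]$;*

*(ii) if $\mathsf M$ does not halt, $C_\Sigma\le C_1+C_2-\Gamma$.*

*Proof.* See the end of Section 3.3. □

Taking $\Gamma>2\Delta$ gives the following.

**Corollary 1.** *For no constant $\Delta$ is there an algorithm that computes $C_\Sigma$ to within $\Delta$ bits for all rational broadcast channels.*

We next make precise which characterizations are ruled out.

**Definition 3.** A *bounded characterization* is an algorithm that maps each rational channel to an integer $N$ and a computable continuous function $\varphi(P,R_1,R_2)$, where $P$ is a distribution on $N$ points. It is required that the capacity region be the convex hull of the pairs in $[0,|\mathcal Y_1|]\times[0,|\mathcal Y_2|]$ for which $\varphi(P,R_1,R_2)\ge0$ for some $P$.

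This covers every expression built from finitely many non-strict mutual information inequalities, Markov chain conditions and factorizations. Several conditions are combined by taking a minimum, and finite unions by taking a maximum. The number of letters and the sizes of the auxiliary alphabets may be any computable functions of the channel.

**Corollary 2.** *The capacity region of the broadcast channel with feedback has no bounded characterization.*

*Proof.* Suppose that one exists, and apply it to the channel of Theorem 1 with $\Gamma=1$. Maximize $\varphi$ over all $P$ and all pairs in the box with $R_1+R_2\ge C_1+C_2-\frac12$. The domain is a rational polytope, so the maximum can be computed to any accuracy. It is negative exactly when $\mathsf M$ does not halt. The non-halting machines could therefore be enumerated, which is impossible. □

**Remark 1.** Corollary 2 does not conflict with multi-letter limits [13], or with first-order descriptions whose auxiliary alphabets are unbounded [15].

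## 3 Switched Broadcast Channels

### 3.1 Subgroup Tests

Let $\mathbb F(\Sigma)$ be the free group on a finite set $\Sigma$, with identity $e$. A *finite action* assigns a permutation $\sigma_s$ of a nonempty finite set $\Omega$ to each $s\in\Sigma$. It extends to words by $\sigma_{uw}=\sigma_u\sigma_w$. The stabilizer of $x\in\Omega$ is $\mathrm{Stab}(x)=\{w:\sigma_wx=x\}$.

A *subgroup test* [2] is a probability distribution on finitely many challenges. Each challenge accepts or rejects a point $x$ according to which words of a fixed finite set lie in $\mathrm{Stab}(x)$. The *value* of an action is the probability that a random challenge accepts a uniformly random point.

We use the following result, which builds on [11]. It is Main Theorem II of [2] combined with the main theorem of [3].

**Theorem 2.** *(Undecidability of Subgroup Tests [2, 3]) There is an algorithm that maps a Turing machine $\mathsf M$ to a subgroup test and a rational $\lambda_0>0$ with the following property. If $\mathsf M$ halts, some finite action has value $1$. Otherwise every finite action has value at most $1-\lambda_0$.*

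Our channels can certify that a word fixes a point, but not directly that it moves a point. We therefore need a monotone form of Theorem 2. Given a family $\mathcal D$ of finite sets of words, call $x$ *good* if some member of $\mathcal D$ is contained in $\mathrm{Stab}(x)$, and *bad* otherwise.

**Lemma 1.** *From $\mathsf M$ one can compute a finite set $\Sigma$, an element $j\in\Sigma$, a finite set $\mathcal K\subset\mathbb F(\Sigma)$, a nonempty family $\mathcal D$ of subsets of $\mathcal K$, and a rational $\lambda>0$ such that:*

*(i) if $\mathsf M$ halts, there is a finite action in which every point is good and $\sigma_j$ is an involution without fixed points;*

*(ii) otherwise, in every finite action, the number of bad points plus the number of fixed points of $\sigma_j$ is at least $\lambda|\Omega|$.*

*Proof.* See Appendix A. □

### 3.2 System Model

Fix the output of Lemma 1. Let $\mathcal B$ be the set of all prefixes of the reduced words in $\mathcal K\cup\{e,j\}$. Let $r\ge2$ be an integer with $2^r\ge2|\mathcal K|$.

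*Sites and coins.* Channel use $i$ has two *sites*, $(i,0)$ and $(i,1)$, and $J$ denotes the map that exchanges them. At each site $x$, the channel draws independent uniform signs $Q(\theta,x)\in\{\pm1\}$ for $\theta=0,\dots,r$. We call $(\theta,x)$ a *coin of type* $\theta$.

*Flags.* At each site, the source chooses signs

$$F_{w,l}(x),\quad \bar F_w(x),\quad P_s(x)\qquad (w\in\mathcal B,\ 1\le l\le r,\ s\in\Sigma\cup\{e\}),$$

called *basic flags*. They must satisfy the following constraint:

$$\text{for some }\mathcal N\in\mathcal D,\quad F_{w,l}(x)=F_{e,l}(x)\ \text{ for all }w\in\mathcal N\text{ and all }l.\tag{2}$$

Setting every flag to $+1$ is always allowed.

*Wires.* The channel has a finite set of *wires*. At each site, wire $a$ has a *tap* $V_a(x)$ and a *flag* $G_a(x)$, as listed in the table. The first three rows are the *basic wires*, and the type of a basic wire is the type of the coin in its tap. The last three rows are the *product wires*.

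| Index | Tap $V_a(x)$ | Flag $G_a(x)$ |
|---|---|---|
| $w\in\mathcal B,\ 1\le l\le r$ | $Q(l,x)$ | $F_{w,l}(x)$ |
| $w\in\mathcal B$ | $Q(1,x)$ | $\bar F_w(x)$ |
| $s\in\Sigma\cup\{e\}$ | $Q(0,x)$ | $P_s(x)$ |
| $w\in\mathcal B,\ 2\le l\le r$ | $Q(1,x)\,Q(l,x)$ | $F_{w,1}(x)\,F_{w,l}(x)$ |
| one wire | $Q(1,x)\,Q(2,Jx)$ | $F_{e,1}(x)\,F_{j,2}(x)$ |
| $s\in\Sigma\cup\{e\}$, with $w,ws\in\mathcal B$ | $Q(0,x)\,F_{w,1}(x)$ | $P_s(x)\,\bar F_{ws}(x)$ |

*Weights.* Let $p$ and $q$ be the numbers of basic and product wires. The product wires are given the weights $m_a=1,2,\dots,2^{q-1}$. The basic wires are given distinct powers of two, each at least $16c_1 2^q$, where $c_1$ is the absolute constant in (12) below. Put $m=\sum_a m_a$.

*Cells.* Let $L$ be a positive integer. Each site $x$ and wire $a$ have two *cells*, $(x,a,+)$ and $(x,a,-)$, of $Lm_a$ bits each. With $b=2Lm$, the cells of one channel use hold $2b$ bits. For such an array $Z$, let $Z[V]$ be the $b$ bits in the cells $(x,a,V_a(x))$. Define $Z[G]$ in the same way.

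**Definition 4.** The input of the *switched broadcast channel* consists of two arrays $S_1,A$ of $2b$ bits, a string $S_2$ of $b$ bits, and basic flags satisfying (2) at both sites. The outputs are

$$Y_1=\big(S_1+Z,\ A\big),\qquad Y_2=\big(Q,\ S_2+Z[V],\ A[G]\big),\tag{3}$$

where $Z$ is a uniform array of $2b$ bits, and $Z$, $Q$ and the input are independent.

The channel is rational and memoryless. Both $S_1+Z$ and $(Q,S_2+Z[V])$ are independent of the input, so $C_1=2b$ and $C_2=b$.

### 3.3 Inner and Outer Bounds on the Capacity Region

**Theorem 3.** *(Inner Bound for Switched Broadcast Channel) If $\mathsf M$ halts, then for every $L$ the pair $(2b,b)$ lies in the capacity region with feedback.*

*Proof.* See Appendix B. □

**Theorem 4.** *(Outer Bound for Switched Broadcast Channel) From $\mathsf M$ one can compute $L$ and a rational $\delta>0$ with the following property. If $\mathsf M$ does not halt, then for every $n\ge2$, all independent finite-valued $W_1,W_2$, and every encoder of the form (1),*

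$$I(W_1;Y_1^n)+I(W_2;Y_2^n)\le n(3b-\delta).\tag{4}$$

*Proof.* See Appendix C. □

**Remark 2.** Theorem 4 assumes no structure of the encoder. Its proof runs the code twice, with the same messages and the same output at user 1, but with different coins. An entropy argument shows that the flags of the two runs cannot agree much more often than the taps do. When the coins of the two runs are negatively correlated, this forces almost every basic flag to copy a single coin. The product wires then force the copying maps to compose correctly.

*Proof of Theorem 1.* Take $L$ and $\delta$ from Theorem 4, and let $t=\lceil\Gamma/\delta\rceil$. The algorithm outputs $t$ independent copies of the switched channel used in parallel, for which $C_1=2bt$ and $C_2=bt$.

If $\mathsf M$ halts, apply Theorem 3 to each copy. Otherwise, note that an encoder for $n$ uses of the parallel channel is also an encoder for $tn$ uses of one copy. Thus

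$$I(W_1;Y_1^n)+I(W_2;Y_2^n)\le n(C_1+C_2-\Gamma)\qquad(n\ge 2),\tag{5}$$

and Fano's inequality gives (ii). □

## 4 Cooperative Relay Broadcast Channels with Feedback

### 4.1 Feedback to the Source Only

Consider the Fully Cooperative RBC of [17] with orthogonal relay links, as in [4]. Users 1 and 2 observe $(Y_1,X_2)$ and $(Y_2,X_1)$, respectively, where $(Y_1,Y_2)$ are the outputs of a broadcast channel. The relay input $X_k$ is a function of the past observations of user $k$. The source receives both observations through feedback. The Partially Cooperative RBC is the case $|\mathcal X_2|=1$.

**Theorem 5.** *(Sum Capacity of Cooperative RBC with Feedback to the Source) Fix the finite alphabets $\mathcal X_1,\mathcal X_2$ and a constant $\Delta$. No algorithm computes the sum capacity of this RBC to within $\Delta$ bits for all rational broadcast channels.*

*Proof.* Let $C_0=\log|\mathcal X_1|+\log|\mathcal X_2|$, and use the channel of Theorem 1 with $\Gamma>C_0+2\Delta$. If $\mathsf M$ halts, the sum capacity is at least $C_1+C_2$.

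Suppose that $\mathsf M$ does not halt. By induction on time, the relay inputs are functions of the past values of $(Y_1,Y_2)$. The source encoder therefore has the form (1), and (5) holds. The relay links add at most $nC_0$ to the sum of the two mutual informations. Hence the sum capacity is at most $C_1+C_2-\Gamma+C_0$. □

### 4.2 Comparison with Results on RBCs with a Feedback Link between the Users

Suppose that there is no relaying, and that user 1 is shown $Y_2$. By [6] and [17, Theorem 6], the capacity region with feedback consists of the pairs with

$$R_2\le I(U;Y_2),\qquad R_1\le I(X;Y_1,Y_2|U)\tag{6}$$

for some $p(u,x)$. Let $\mathcal R_{\rm out}$ be the intersection of this region with the one obtained by exchanging the users. This is the standard outer bound for the broadcast channel with feedback.

**Proposition 1.** *For every channel produced in Theorem 1, $\mathcal R_{\rm out}=[0,C_1]\times[0,C_2]$. Consequently, it is undecidable whether $\mathcal R_{\rm out}$ is the capacity region of a given rational channel.*

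*Proof.* Clearly $\mathcal R_{\rm out}$ lies in the rectangle. For the reverse inclusion it suffices to treat one copy. Set all flags to $+1$, and let $S_1,S_2,A$ be independent and uniform. Then $H(Y_1,Y_2)=H(Q)+5b$ and $H(Y_1,Y_2|X)=H(Q)+2b$.

With $U=A[G]$, we have $I(U;Y_2)=b$ and $I(X;Y_1,Y_2|U)=2b$. With $U=A$, we have $I(U;Y_1)=2b$ and $I(X;Y_1,Y_2|U)=b$. Hence both regions contain $(2b,b)$. By Theorem 1, the bound is tight exactly when $\mathsf M$ halts. □

**Remark 3.** The single-letter feedback results of [17] thus depend essentially on the link that shows one user the entire output of the other. By Theorem 5, no relay link of fixed capacity can take its place for all channels.

## 5 Concluding Remarks

We showed that the capacity region of the two-user discrete memoryless broadcast channel with feedback is not computable, and that cooperation between the users at a fixed rate does not change this. Exact characterizations with computable cardinality bounds are therefore possible only for restricted classes of channels.

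The alphabets of our channels are very large and grow with the Turing machine. We have not shown uncomputability for alphabets of a fixed size, and the gap in Theorem 1 is additive rather than multiplicative. Our results also make no statement about Gaussian channels. The converse in Appendix C uses little of the channel beyond the two-run inequality of Lemma 2, which may be useful for other feedback problems.

# Appendix

## A Proof of Lemma 1

Take the test of Theorem 2, with generators $\Sigma_0$. Let $\mathcal K_0$ be the set of all words occurring in its challenges. Let $\mathcal D_0$ be the family of subsets of $\mathcal K_0$ that are accepted by every challenge of positive probability.

If $\mathsf M$ halts, some finite action has $\mathrm{Stab}(x)\cap\mathcal K_0\in\mathcal D_0$ for all $x$. Otherwise, in every finite action, this fails for at least a fraction $\lambda_0$ of the points. Neither statement is affected if we adjoin $e$ to $\mathcal K_0$ and to each member of $\mathcal D_0$, and then adjoin the empty set to $\mathcal D_0$. We may therefore assume that $\mathcal D_0$ is nonempty.

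Form $\Sigma$ by adding to $\Sigma_0$ new generators $j$ and $y_{w,k}$, for $w\in\mathcal K_0$ and $k=1,2,3$. Put

$$u_{w,k}=w^{-1}y_{w,k}^{-1}\,j\,y_{w,k},$$

and let $\mathcal K$ consist of these words together with $\mathcal K_0$. Let $\mathcal D$ consist of all sets

$$\mathcal N_0\cup\{u_{w,k(w)}:w\in\mathcal K_0\setminus\mathcal N_0\},$$

where $\mathcal N_0\in\mathcal D_0$ and the indices $k(w)\in\{1,2,3\}$ are arbitrary.

(i) Take two disjoint copies of the given action, so that $|\Omega|$ is even. Let $\sigma_j$ be any involution without fixed points. For $w\in\mathcal K_0$, the graph with edges $\{x,\sigma_wx\}$, $\sigma_wx\ne x$, has maximum degree at most two. It is hence a union of three matchings.

Extend the $k$-th matching to an involution without fixed points. This involution is conjugate to $\sigma_j$, so it is the action of $y_{w,k}^{-1}jy_{w,k}$ for a suitable choice of $\sigma_{y_{w,k}}$. Now whenever $w$ moves $x$, some $u_{w,k}$ fixes $x$. Every point is therefore good.

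(ii) Suppose that $x$ is good through a set built from $\mathcal N_0$, and that $\sigma_j$ fixes none of the points $\sigma_{y_{w,k}}x$. If $u_{w,k}$ fixes $x$, then $\sigma_wx=\sigma_{y_{w,k}}^{-1}\sigma_j\sigma_{y_{w,k}}x\ne x$. Hence $\mathrm{Stab}(x)\cap\mathcal K_0=\mathcal N_0\in\mathcal D_0$. It follows that

$$\lambda_0|\Omega|\le\#\{\text{bad points}\}+3|\mathcal K_0|\cdot\#\{\text{fixed points of }\sigma_j\}.$$

We may take $\lambda=\lambda_0/(3|\mathcal K_0|+1)$. □

## B Proof of Theorem 3

Take the action of Lemma 1(i). We transmit over $B+2$ blocks of $|\Omega|/2$ channel uses each. Identify the sites of each block with $\Omega$ in such a way that $J=\sigma_j$. A superscript $\beta$ denotes the block, and we set $Q^\beta\equiv+1$ and $Z^\beta=0$ for $\beta\le0$.

*Encoding:* In blocks $1,\dots,B$, the inputs $S_1$ and $S_2$ carry fresh message bits for users 1 and 2. After block $\beta$, the source knows $Z^\beta$ from $Y_1$ and $Q^\beta$ from $Y_2$. It chooses the flags

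$$F^\beta_{w,l}(x)=Q^{\beta-1}(l,\sigma_wx),\qquad \bar F^\beta_w(x)=Q^{\beta-2}(1,\sigma_wx),\qquad P^\beta_s(x)=Q^{\beta-1}(0,\sigma_sx).$$

These satisfy (2) because every point is good.

For each wire $a$, there are a delay $d_a$ and a permutation $\phi_a$ such that

$$G_a^\beta(x)=V_a^{\beta-d_a}(\phi_ax)\qquad\text{whenever }\beta>d_a.\tag{7}$$

For the six rows of the table, the pairs $(d_a,\phi_a)$ are $(1,\sigma_w)$, $(2,\sigma_w)$, $(1,\sigma_s)$, $(1,\sigma_w)$, $(1,\mathrm{id})$ and $(1,\sigma_s)$. The first five cases are immediate. For the last, with $y=\sigma_sx$,

$$P_s^\beta(x)\bar F^\beta_{ws}(x)=Q^{\beta-1}(0,y)\,Q^{\beta-2}(1,\sigma_wy)=Q^{\beta-1}(0,y)\,F^{\beta-1}_{w,1}(y).$$

The source fills the cells of $A$ with earlier noise:

$$A^\beta(x,a,\pm)=Z^{\beta-d_a}(\phi_ax,a,\pm).$$

*Decoding:* User 1 reads $Z^1,\dots,Z^B$ from $A$ and recovers $S_1$. By (7), the cells $A[G]$ seen by user 2 are the cells $Z[V]$ that covered $S_2$, in a known order. Hence user 2 recovers $S_2$.

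There are no errors, and the rates are $(2b,b)\,B/(B+2)$. Letting $B\to\infty$ completes the proof. □

## C Proof of Theorem 4

Let $L\ge1$ and $0<\delta\le1$ be parameters to be chosen at the end. Suppose that some encoder violates (4). We construct an action on the set $\Omega$ of all $2n$ sites that contradicts Lemma 1(ii).

The constants implicit in $O(\cdot)$ are computable from $(\Sigma,\mathcal K,\mathcal D)$. They do not depend on $L$, $\delta$, $n$ or the encoder. Symbols without a time index denote entire sequences.

### C.1 Entropy Bounds

Put $T_{1,i}=S_{1,i}+Z_i$ and $T_{2,i}=S_{2,i}+Z_i[V_i]$. Since $Z_i$ is fresh and uniform, the following hold.

- $W_1,W_2,T_1,Q$ are independent, and $T_1$ and $Q$ are uniform.
- $(Q,T_2)$ is independent of $(W_1,W_2)$.

Moreover, by induction, the input at time $i$ is a function of $(W_1,W_2,T_1^{i-1},Q^{i-1})$.

The independence relations give

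$$\begin{aligned}I(W_1;Y_1^n)&=H(A|T_1)-H(A|W_1,T_1),\\ I(W_2;Y_2^n)&=H(A[G]\,|\,Q,T_2)-H(A[G]\,|\,W_2,Q,T_2).\end{aligned}$$

The leading terms are at most $2bn$ and $bn$. As (4) fails, we have

$$H(A)\ge(2b-\delta)n,\qquad H(A|W_1,T_1)\le\delta n,\qquad H(A[G]\,|\,W_2,Q,T_2)\le\delta n.\tag{8}$$

Define $\Psi=(W_1,W_2,T_1,A)$. Since $(W_1,T_1)$ is independent of $(W_2,Q)$, both $I(\Psi;Q)$ and $I(A;W_2)$ are at most $H(A|W_1,T_1)$. Hence

$$I(\Psi;Q)\le\delta n,\qquad H(A|W_2)\ge(2b-2\delta)n.\tag{9}$$

### C.2 Comparison of Two Runs

Let $(\Psi,Q,Q')$ have any joint distribution in which both $(\Psi,Q)$ and $(\Psi,Q')$ have the law induced by the code. Each pair determines a run of the code, and primes refer to the second run. The two runs have the same $A$. Put $\kappa=4(r+1+p)$.

**Lemma 2.** *For every such joint distribution,*

$$\mathsf E\sum_{x,a}m_aG_a(x)G'_a(x)\le\mathsf E\sum_{x,a}m_aV_a(x)V'_a(x)+\frac{4\kappa+8\delta}{L}\,n.$$

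*Proof.* Let $\Pi$ consist of the coins and basic flags of both runs. Then $H(\Pi)\le\kappa n$, and $\Pi$ determines $G,G',V,V'$. Define

$$N_G=\sum_{x,a}Lm_a\,\mathbf 1\{G_a(x)=G'_a(x)\},\qquad N_V=\sum_{x,a}Lm_a\,\mathbf 1\{V_a(x)=V'_a(x)\}.$$

Let $\Theta$ consist of the $N_G$ bits of $A$ selected by both $G$ and $G'$. The remaining cells of $A$ hold $2bn-N_G$ bits. By (9),

$$H(\Theta|W_2,\Pi)\ge H(A|W_2,\Pi)-(2bn-\mathsf EN_G)\ge\mathsf EN_G-(\kappa+2\delta)n.$$

Given $\Pi$, the string $\Theta$ is a function of $A[G]$, and also of $A[G']$. By (8), both $H(\Theta|W_2,\Pi,T_2)$ and $H(\Theta|W_2,\Pi,T_2')$ are at most $\delta n$. Therefore

$$H(\Theta|W_2,\Pi)\le I(\Theta;T_2|W_2,\Pi)+\delta n\le I(T_2;T_2'|W_2,\Pi)+2\delta n.$$

It remains to bound the last mutual information. In the first run,

$$T_{1,i}[V_i]=T_{2,i}+S_{2,i}+S_{1,i}[V_i],$$

where $S_{1,i}$ and $S_{2,i}$ are functions of $(W_1,W_2,T_1^{i-1},Q^{i-1})$. The same holds in the second run. Given $(W_1,W_2,\Pi)$, we can thus recover $T_1$ recursively from $T_2$, $T_2'$ and the cells of $T_1$ selected by neither $V$ nor $V'$. These cells hold $N_V$ bits. Hence

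$$H(T_2,T_2'|W_2,\Pi)\ge H(T_1|W_1,W_2,\Pi)-\mathsf EN_V\ge(2b-\kappa)n-\mathsf EN_V.$$

Each of $T_2,T_2'$ has $bn$ bits, so $I(T_2;T_2'|W_2,\Pi)\le\mathsf EN_V+\kappa n$.

Combining these bounds gives $\mathsf EN_G\le\mathsf EN_V+(2\kappa+4\delta)n$. The lemma follows because $\mathbf 1\{g=g'\}=(1+gg')/2$ for signs $g,g'$. □

### C.3 Passage to Uniform Coins

Given $\Psi$, the coins need not be uniform. We correct this with Marton's sequential coupling [19].

Let $\tilde Q$ be uniform and independent of $\Psi$. For $i=1,\dots,n$, generate $Q_i$ from $\tilde Q_i$, using fresh randomness, by a maximal coupling of the uniform law with $p(q_i|\Psi,Q^{i-1})$. Then $(\Psi,Q)$ has the law induced by the code. The chain rule, Pinsker's inequality, Jensen's inequality and (9) give

$$\sum_{i=1}^n\Pr(Q_i\ne\tilde Q_i)\le n\sqrt\delta.$$

Given $\Psi$, the flags at time $i$ are randomized functions of $\tilde Q^{i-1}$ alone.

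Let $\zeta$ be a vector of signs indexed by the coins. It may be random and may depend on $\Psi$, but $(\Psi,\zeta)$ must be independent of $\tilde Q$. Let $\tilde Q'=\zeta\tilde Q$, with coordinatewise multiplication. Generate $Q$ from $\tilde Q$ and $Q'$ from $\tilde Q'$ by independent applications of the coupling. Lemma 2 applies to $(\Psi,Q,Q')$.

Let $\tilde V,\tilde V'$ be the taps computed with $\tilde Q,\tilde Q'$ in place of $Q,Q'$, and with the flags unchanged. The wires of one channel use have total weight $2m$. We conclude that

$$\mathsf E\sum_{x,a}m_aG_a(x)G_a'(x)\le\mathsf E\sum_{x,a}m_a\tilde V_a(x)\tilde V'_a(x)+\varepsilon n,\qquad\varepsilon:=\frac{4\kappa+8\delta}{L}+8m\sqrt\delta.\tag{10}$$

We assume from now on that $\varepsilon\le1$.

### C.4 Basic Flags Copy Single Coins

Condition on $\Psi$. For a basic wire $a$ and a site $x$, expand $f(\tilde Q)=\mathsf E[G_a(x)|\Psi,\tilde Q]$ as

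$$f(\tilde Q)=\sum_{\mathcal U}\hat f(\mathcal U)\prod_{u\in\mathcal U}\tilde Q(u),$$

where $\mathcal U$ ranges over sets of coins. Then $\sum_{\mathcal U}\hat f(\mathcal U)^2\le1$, and

$$\mathsf E[G_a(x)G_a'(x)\,|\,\Psi,\zeta]=\sum_{\mathcal U}\hat f(\mathcal U)^2\prod_{u\in\mathcal U}\zeta(u).\tag{11}$$

Let $\eta_a(x)=1-\sum_u\hat f(\{u\})^2$.

We use the theorem of Friedgut, Kalai and Naor [8] (see also [20]). It states that there is an absolute constant $c_0$, which we take to be a positive integer, with the following property. If a $\pm1$-valued function of uniform signs has squared first-level coefficients summing to at least $1-\eta$, then it differs from some coordinate or its negative with probability at most $c_0\eta$.

Let $h=\mathrm{sgn}f$, with $\mathrm{sgn}\,0=1$, and let $f_1$ be the first-level part of $f$. Write $\eta=\eta_a(x)$. Since $|f|\le1$ and $\mathsf Ef^2\ge1-\eta$, we have

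$$\Pr(G_a(x)\ne h)\le\eta,\qquad\mathsf E(h-f)^2\le\eta,\qquad\mathsf E(f-f_1)^2\le\eta.$$

Thus $\mathsf E(h-f_1)^2\le4\eta$, and the theorem applies to $h$ with $4\eta$ in place of $\eta$. Hence there are a coin $\pi_a(x)$ and a sign $s_a(x)$, both depending on $\Psi$, such that

$$\mathrm{err}_a(x):=\Pr\big(G_a(x)\ne s_a(x)\tilde Q(\pi_a(x))\,\big|\,\Psi\big)\le c_1\eta_a(x),\qquad c_1:=4c_0+1.\tag{12}$$

We call $\pi_a(x)$ a *pointer*. We may assume that it does not belong to the channel use of $x$. Indeed, such a coin gives error exactly $\frac12$, and any other coin with a suitable sign does at least as well.

Now apply (10) with $\zeta$ independent of $\Psi$ and having independent coordinates of mean $-\frac12$. Negative correlation is used here as in the dictatorship test of [12]. Conditionally on $\Psi$, the terms of (10) satisfy the following bounds.

1. For a basic wire, the tap term equals $-\frac12$. By (11), the flag term is at least
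$$-\tfrac12\big(1-\eta_a(x)\big)-\tfrac18\eta_a(x)=-\tfrac12+\tfrac38\eta_a(x).$$

2. For a product wire, the tap term is at most $\frac14$. This is clear for a product of two distinct coins. In the last row of the table, $\zeta(0,x)$ is independent of the flags at $x$ in both runs. The term is therefore $-\frac12\mathsf E[F_{w,1}(x)F'_{w,1}(x)|\Psi]$, which is at most $\frac14$ by item 1.

3. For a product wire whose flag is $G_aG_{a'}$, the flag term is at least $\frac14-4\,\mathrm{err}_a(x)-4\,\mathrm{err}_{a'}(x)$. This is because exact copies of coins would give $\frac14$ or $1$.

The product wires have total weight less than $2^q$. For a basic wire, (12) and the choice of weights give $\frac38m_a\eta_a(x)\ge6\cdot2^q\,\mathrm{err}_a(x)$. Substituting in (10), we obtain

$$\mathsf E\sum_{x}\sum_{a\text{ basic}}\mathrm{err}_a(x)\le\varepsilon n.\tag{13}$$

### C.5 The Pointers Form Permutations

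Replace every basic flag by its copy $s_a(x)\tilde Q(\pi_a(x))$, in both runs. Each product $G_a(x)G'_a(x)$ then becomes a monomial in $\zeta$, which we call a *flag monomial*. Likewise, each $\tilde V_a(x)\tilde V'_a(x)$ becomes a *tap monomial*. Let

$$\Phi(\zeta)=\sum_{x,a}m_a\big(\text{flag monomial}-\text{tap monomial}\big),$$

reduced using $\zeta(u)^2=1$. This is a multilinear polynomial of degree at most two that depends on $\Psi$. No tap monomial is constant, so the constant term of $\Phi$ is nonnegative. In particular, $\max\Phi\ge0$.

By (13), the replacement changes the difference of the two sums in (10) by at most $8m\varepsilon n$ in expectation. Choose $\zeta$, as a function of $\Psi$, to maximize $\Phi$. Then (10) gives $\mathsf E\max\Phi\le(1+8m)\varepsilon n$. We can therefore fix a value of $\Psi$ for which

$$\max_\zeta\Phi(\zeta)+\sum_x\sum_{a\text{ basic}}\mathrm{err}_a(x)=O(\varepsilon n).\tag{14}$$

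*Linear terms.* Let $\Phi_1$ be the linear part of $\Phi$. By multilinearity, the bound on $\Phi$ in (14) holds on the whole solid cube. Evaluate $\Phi$ at the point whose coordinates are $\sqrt\varepsilon$ times the signs of the coefficients of $\Phi_1$. The quadratic part contributes at least $-4m\varepsilon n$. Hence $\|\Phi_1\|_1=O(\sqrt\varepsilon\,n)$.

Only basic wires contribute to $\Phi_1$. For a coin $u$, let $n_a(u)$ be the number of sites $x$ with $\pi_a(x)=u$. Let $\mathcal A(u)$ be the set of basic wires that have the type of $u$. The coefficient of $\zeta(u)$ is the integer

$$\sum_{a\text{ basic}}m_an_a(u)-\sum_{a\in\mathcal A(u)}m_a.$$

It therefore vanishes for all but $O(\sqrt\varepsilon\,n)$ coins.

Call $u$ *regular* if $n_a(u)=\mathbf 1\{a\in\mathcal A(u)\}$ for all basic $a$. The binary expansion is the unique shortest way to write an integer as a sum of powers of two. So if the coefficient vanishes, then $\sum_an_a(u)\ge|\mathcal A(u)|$, with equality only if $u$ is regular. For the other coins, $\sum_an_a(u)-|\mathcal A(u)|\ge-p$. On the other hand,

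$$\sum_u\sum_an_a(u)=2np=\sum_u|\mathcal A(u)|.$$

It follows that all but $O(\sqrt\varepsilon\,n)$ coins are regular.

After changing $O(\sqrt\varepsilon\,n)$ pointers, each $\pi_a$ is thus a bijection from $\Omega$ to the coins of the type of $a$. We regard it as a permutation of $\Omega$. Write $\pi_{w,l}$, $\bar\pi_w$ and $\tau_s$ for the permutations belonging to $F_{w,l}$, $\bar F_w$ and $P_s$. Let $\hat\Phi$ be the polynomial formed from the changed pointers. It has only quadratic terms, and $\max\hat\Phi=O(\sqrt\varepsilon\,n)$.

*Quadratic terms.* View quadratic monomials as edges between coins. For each product wire, the flag monomials form a perfect matching between the coins of two distinct types, and so do the tap monomials. The graph of $\hat\Phi$ therefore has maximum degree at most $2q$, and it is a union of at most $4q$ matchings.

For one of these matchings, choose $\zeta$ uniformly subject to the condition that each of its monomials equals the sign of its coefficient. All other monomials then have mean zero. Hence the absolute coefficients on the matching sum to at most $\max\hat\Phi$, and

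$$\|\hat\Phi\|_1=O(\sqrt\varepsilon\,n).$$

The coefficient of an edge is the total weight of the wires having it as a flag monomial, minus the total weight of the wires having it as a tap monomial. The weights are distinct powers of two, so this integer vanishes only if the two sets of wires coincide. Thus, for each product wire, all but $O(\sqrt\varepsilon\,n)$ of its flag monomials are tap monomials of the same wire.

Write $\alpha\approx\alpha'$ if two permutations differ at $O(\sqrt\varepsilon\,n)$ sites. The last three rows of the table now give

$$\pi_{w,l}\approx\pi_{w,1},\qquad\pi_{j,2}\approx J\pi_{e,1},\qquad\bar\pi_{ws}\approx\pi_{w,1}\tau_s.\tag{15}$$

### C.6 Construction of the Action

Define $\sigma_s=\tau_s\tau_e^{-1}$ for $s\in\Sigma$, and put $\pi=\pi_{e,1}$. The last relation of (15), with $s=e$, gives $\bar\pi_w\approx\pi_{w,1}\tau_e$ for all $w\in\mathcal B$. Hence $\pi_{ws,1}\approx\pi_{w,1}\sigma_s$ whenever $s\in\Sigma$ and $w,ws\in\mathcal B$.

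This relation can be used in either direction, and $\mathcal B$ is closed under prefixes. Induction on word length and the first relation of (15) therefore yield

$$\pi_{w,l}\approx\pi\sigma_w\qquad(w\in\mathcal B,\ 1\le l\le r).\tag{16}$$

By the second relation of (15), $\pi\sigma_j\approx J\pi$. Since $J$ has no fixed points, $\sigma_j$ has $O(\sqrt\varepsilon\,n)$ fixed points.

Call a site $x$ *clean* if none of its pointers was changed, (16) holds with equality at $x$ for all $w$ and $l$, and $\sum_a\mathrm{err}_a(x)<\frac12$. By (14) and (16), all but $O(\sqrt\varepsilon\,n)$ sites are clean.

We claim that every clean site is good. Suppose that $x$ is clean and bad. If $w\in\mathcal K$ moves $x$, then the copies of $F_{w,l}(x)$ and $F_{e,l}(x)$, for $1\le l\le r$, involve $2r$ distinct coins. They agree for all $l$ with probability $2^{-r}$, whatever their signs.

Since $x$ is bad, every member of $\mathcal D$ contains a word that moves $x$. The copies therefore satisfy (2) with probability at most $|\mathcal K|2^{-r}\le\frac12$. The true flags always satisfy (2), so $\sum_a\mathrm{err}_a(x)\ge\frac12$. This contradicts the cleanness of $x$.

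We have constructed a finite action in which the bad points and the fixed points of $\sigma_j$ together number at most $c\sqrt\varepsilon\,|\Omega|$. The constant $c$ is computable and does not depend on $L$ or $\delta$. Choose a rational $\varepsilon_0\in(0,1]$ with $c\sqrt{\varepsilon_0}<\lambda$, and set

$$L=\left\lceil\frac{8\kappa+16}{\varepsilon_0}\right\rceil,\qquad\delta=\left(\frac{\varepsilon_0}{16m}\right)^2.$$

Then $\varepsilon\le\varepsilon_0$ in (10). If $\mathsf M$ does not halt, the action contradicts Lemma 1(ii). Hence (4) holds. □
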